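\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathbb F_2}

\title{Pivot-minor-closed classes are polynomially $\chi$-bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every graph $H$ there is an integer $c$ such that every graph $G$ with no pivot-minor isomorphic to $H$ has chromatic number at most $\omega(G)^c$.
This answers a question of Kim and Oum from 2021, and it implies the corresponding conjecture of Kim, Kwon, Oum, and Sivaraman for vertex-minors.
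\end{abstract}

\section{Introduction}

Vertex-minors and pivot-minors are the containment relations that accompany rank-width and its relatives.
Excluding certain graphs under these relations forces a strong decomposition.
For instance, excluding a circle graph as a vertex-minor bounds rank-width~\cite{GKMW}.
Ahn, Hendrey, Kwon, and Oum~\cite{AHKO} showed that rank-depth is bounded once we exclude two pivot-minors: a path, and two cliques joined by a half graph.
We study what is forced when the excluded graph is arbitrary.

A class of graphs is \emph{$\chi$-bounded} if there is a function $f$ such that the chromatic number $\chi(G)$ and the clique number $\omega(G)$ satisfy $\chi(G)\le f(\omega(G))$ for every induced subgraph $G$ of a graph in the class.
It is \emph{polynomially $\chi$-bounded} if $f$ can be taken to be a polynomial.
The second property is strictly stronger, as shown by Bria\'nski, Davies, and Walczak~\cite{BDW}.
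The main results and the main conjecture for vertex-minors are the following.

\begin{theorem}[Bonamy and Pilipczuk~\cite{BP}]
Every class of bounded rank-width is polynomially $\chi$-bounded.
\end{theorem}

\begin{theorem}[Davies and McCarty~\cite{DM}]\label{thm:circle}
Every circle graph $G$ satisfies $\chi(G)\le 7\omega(G)^2$.
\end{theorem}

\begin{theorem}[Davies~\cite{DaviesVM}]
For every graph $H$, the class of graphs with no vertex-minor isomorphic to $H$ is $\chi$-bounded.
\end{theorem}

\begin{conjecture}[Kim, Kwon, Oum, and Sivaraman~\cite{KKOS}]\label{conj:vm}
For every graph $H$, the class of graphs with no vertex-minor isomorphic to $H$ is polynomially $\chi$-bounded.
\end{conjecture}

Excluding a pivot-minor is a much weaker assumption.
For example, no bipartite graph has a triangle as a pivot-minor, whereas every graph is a vertex-minor of a bipartite graph.
Choi, Kwon, and Oum~\cite{CKO} conjectured that excluding a pivot-minor still gives a $\chi$-bounded class, and Kim and Oum~\cite{KO} asked whether
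\begin{quote}
for every graph $H$, the class of graphs with no pivot-minor isomorphic to $H$ is polynomially $\chi$-bounded.
\end{quote}
Davies~\cite{DaviesEH} established a necessary condition, namely that these classes have the Erd\H{o}s--Hajnal property.
Our main theorem says that the answer is yes.

\begin{theorem}\label{thm:main}
For every graph $H$, there is an integer $c$ such that every graph $G$ with no pivot-minor isomorphic to $H$ satisfies $\chi(G)\le\omega(G)^c$.
\end{theorem}

A graph with no vertex-minor isomorphic to $H$ has no such pivot-minor either, so Theorem~\ref{thm:main} implies Conjecture~\ref{conj:vm}.
It also shows that an $n$-vertex graph $G$ in such a class has an independent set of size at least $n/\omega(G)^c$.
We do not obtain an explicit value of $c$.

The proof needs no structure theorem.
It relies on Theorem~\ref{thm:circle} and on the Erd\H{o}s--Hajnal theorem of Davies, and it borrows several ideas.
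Our first reduction uses the delayed decompositions of Bourneuf and Thomass\'e~\cite{BT}, with the delay increased by one level.
It allocates colors as in the substitution theorem of Chudnovsky, Penev, Scott, and Trotignon~\cite{CPST}.
The layers that it produces resemble the multicovers used in~\cite{CSS,DaviesVM}.
We also use the maximum clique argument of Wagon~\cite{Wagon}, and we spend auxiliary vertices to undo a flip by pivoting, as in~\cite{AHKO}.

Section~\ref{sec:prelim} describes pivot-minors in terms of bilinear forms.
Section~\ref{sec:layers} reduces the theorem to coloring edges whose ends are distinguished by many separate layers of vertices.
Section~\ref{sec:heavy} sets up the analysis of a counterexample.
In Section~\ref{sec:links}, we show that the layers can be used independently of each other.
In Section~\ref{sec:defects}, we define a small configuration called a defect, and we construct $H$ from many defects.
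In Section~\ref{sec:coloring}, we show that a graph without defects behaves like a circle graph or a line graph, and we color it.
Section~\ref{sec:proof} assembles these steps.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite and simple.
A vertex outside a set $X$ is \emph{pure} to $X$ if it is complete or anticomplete to $X$.
The set $X$ is a \emph{module} if every vertex outside $X$ is pure to it.
For a set $E$ of edges, $V(E)$ is the set of their ends, $E[X]$ is the set of those with both ends in $X$, and $\chi(E)$ is the chromatic number of the graph that they form.
Note that $\chi(E\cup E')\le\chi(E)\chi(E')$.

\subsection{Pivot-minors and bilinear forms}

The \emph{local complementation} $G*v$ complements the subgraph induced on the neighbors of $v$.
\emph{Pivoting} an edge $uv$ gives the graph $G*u*v*u$.
A \emph{vertex-minor} is obtained by local complementations and vertex deletions, and a \emph{pivot-minor} by pivotings and vertex deletions.

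We regard the vertices of $G$ as a basis of a vector space over $\F$.
This space carries the alternating bilinear form in which $u\cdot v=1$ exactly when $u$ and $v$ are adjacent.
The \emph{trace} of a vector $x$ on a set of vectors is the function $y\mapsto x\cdot y$ on that set.
The \emph{Gram graph} of a family of vectors has a vertex for each member, and two members are adjacent if their product is $1$.
For functions $\varphi,\psi$, we write $(\varphi\wedge\psi)(x,y)=\varphi(x)\psi(y)+\varphi(y)\psi(x)$, and here a vector stands for its trace.

To \emph{eliminate} an edge $uv$ is to pivot it and then delete $u$ and $v$.
By the description of pivoting in~\cite{Oum}, this replaces $x\cdot y$ by
\begin{equation}\label{eq:pivot}
x\cdot y+(x\cdot u)(y\cdot v)+(x\cdot v)(y\cdot u).
\end{equation}
For $K\subseteq V(G)$, let $\langle K\rangle$ be the span of $K$, and let $\rad K$ be the space of vectors in $\langle K\rangle$ orthogonal to $K$.
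A set $W$ is \emph{nonsingular} if $\rad W=0$.
In that case, let $G/W$ be the Gram graph of the projections of the other vertices along $\langle W\rangle$ onto $W^\perp$.
For an edge, this is \eqref{eq:pivot}.
In general, $G/W$ is obtained by eliminating edges one at a time, so it is a pivot-minor of $G$.
We say that it arises by \emph{eliminating} $W$.

\begin{lemma}\label{lem:elim}
Let $K,B,X\subseteq V(G)$ be disjoint, and suppose that the traces of the vertices in $B$ on $\rad K$ form a basis of the dual of $\rad K$.
Then $K\cup B$ is nonsingular.
If $\hat x\in x+\langle K\cup B\rangle$ is orthogonal to $K$ for each $x\in X$, then the subgraph of $G/(K\cup B)$ induced on $X$ is the Gram graph of the vectors $\hat x$.
\end{lemma}
\begin{proof}
Let $k\in\langle K\rangle$ and $b\in\langle B\rangle$, and suppose that $k+b$ is orthogonal to $K$.
Then $b$ is orthogonal to $\rad K$, so $b=0$ and $k\in\rad K$.
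If $k$ is also orthogonal to $B$, then $k=0$, which proves the first statement.
The same argument shows that $\hat x$ differs from the projection of $x$ by a vector in $\rad K$, and this affects no product.
\end{proof}

Let $H^+$ be the lexicographic product of four copies of $H$.
Every coloring of its vertices with four colors contains a monochromatic induced copy of $H$.

\begin{lemma}\label{lem:extra}
If $v\in W$ and $G/W$ contains $H^+$ as an induced subgraph, then $G-v$ has a pivot-minor isomorphic to $H$.
\end{lemma}
\begin{proof}
The inverse of the adjacency matrix of $G[W]$ has a nonzero entry in some position $(v,w)$, and so $W'=W\setminus\{v,w\}$ is nonsingular.
Color the vertices of $H^+$ by their adjacency to $v$ and $w$ in $G/W'$.
By \eqref{eq:pivot}, eliminating $vw$ changes nothing inside a color class.
Hence $(G-v)/W'$ contains $H$.
\end{proof}

The next lemma is a direct computation.

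\begin{lemma}\label{lem:path}
Let $p_1\cdots p_r$ be an induced path.
If $r$ is odd, then its radical is spanned by $p_1+p_3+\dots+p_r$.
If $r$ is even, then it is nonsingular, and eliminating it adds to the adjacency of the other vertices the sum of $p_i\wedge p_j$ over all $i<j$ with $i$ odd and $j$ even.
\end{lemma}

Distinct vertices $n,n'\notin U$ are \emph{linked by $U$} if some $K\subseteq U$ has $\rad K=\{0,\rho\}$ with $\rho\cdot n=\rho\cdot n'=1$.

\begin{lemma}\label{lem:three}
Let $G[U]$ be connected.
Among any three vertices outside $U$ that have neighbors in $U$, some two are linked by $U$.
\end{lemma}
\begin{proof}
Call the three vertices terminals.
We may assume that no two have a common neighbor in $U$.
Let $K\subseteq U$ be a minimal connected set containing a neighbor of each terminal.
Each vertex of $G[K]$ that is not a cut vertex is the only neighbor in $K$ of some terminal, so there are at most three such vertices.
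Hence $G[K]$ is a path, a subdivided claw, or a triangle with three pendant paths, called legs, which may have length zero.

A path of odd order links the terminals at its ends.
On a path of even order, the third terminal has a neighbor at even distance from one of the ends, and we use the subpath from that end to the first such neighbor.
In a subdivided claw, we use a path of even length between two leaves.

Now suppose that there is a triangle.
If two legs have different parities, we use the path between their ends.
If all legs are even, we use all of $K$, and $\rho$ is the sum of the vertices at even distance from the triangle.
If all legs are odd, we use the triangle and two legs, and $\rho$ is the sum of the third vertex of the triangle and the vertices at odd distance from the triangle.
In the last two cases the radical has dimension one, since deleting a leaf and its neighbor preserves this dimension.
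\end{proof}

\subsection{The Erd\H{o}s--Hajnal property}

For the rest of the paper, we fix a graph $H$ with at least two vertices, and $\C$ is the class of graphs with no pivot-minor isomorphic to $H$.

\begin{theorem}[Davies~\cite{DaviesEH}]\label{thm:EH}
There is an integer $\eta$ such that for every $q\ge1$, every graph in $\C$ with at least $q^\eta$ vertices has a clique or an independent set of size $q$.
\end{theorem}

\section{Layered graphs}\label{sec:layers}

An \emph{$m$-layered graph} is a graph $G\in\C$ with disjoint vertex sets $U_1,N_1,\dots,U_m,N_m$ and $A\ne\emptyset$ such that, for every $l$,
\begin{itemize}
\item $G[U_l]$ is connected and every vertex of $N_l$ has a neighbor in $U_l$, and
\item $U_l$ is anticomplete to $A$ and to $U_k\cup N_k$ for every $k>l$.
\end{itemize}
The pair $(U_l,N_l)$ is the $l$-th \emph{layer}, $U_l$ is its \emph{support}, and the vertices of $N_l$ are its \emph{covers}.
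An edge of $G[A]$ is \emph{separated} if every layer has a cover adjacent to exactly one of its ends.
Let $\mathsf P(m)$ be the following statement:
\begin{quote}
there is an integer $c$ such that in every $m$-layered graph, the set $R$ of separated edges satisfies $\chi(R)\le\omega(G[A])^c$.
\end{quote}
Theorem~\ref{thm:main} is $\mathsf P(0)$.
The goal of this section is the following reduction.

\begin{proposition}\label{prop:reduce}
For every $m\ge0$, $\mathsf P(m+1)$ implies $\mathsf P(m)$.
\end{proposition}

A \emph{step} in a graph is a triple $(U,N,X)$ of disjoint vertex sets, with $X\neq\emptyset$, such that
\begin{itemize}
\item every vertex of $U$ is pure to $X$,
\item for each $n\in N$, some vertex of $U$ has opposite adjacency to $n$ and to $X$, and
\item if $U$ is anticomplete to $X$, then $U$ induces a connected subgraph.
\end{itemize}
A step remains a step when $X$ is replaced by a nonempty subset.

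\begin{lemma}\label{lem:delay}
For all $r\ge0$ and $c\ge1$, there is $c'$ with the following property.
Let $\Gamma\in\C$ be equipped with $r$ partitions of its vertex set.
Say that two vertices \emph{clash} if they share a part in one of them, and let $R$ be the set of edges whose ends do not clash.
Suppose that for every step $(U,N,X)$, the edges of $R[X]$ whose ends have different traces on $N$ form a set of chromatic number at most $\omega(\Gamma[X])^c$.
Then $\chi(R)\le\omega(\Gamma)^{c'}$.
\end{lemma}
\begin{proof}
We may assume that $\omega:=\omega(\Gamma)\ge2$.
We define a rooted tree of vertex sets with root $V(\Gamma)$.
The only child of a singleton is the same singleton.
The children of any other module $X$ are $\{x\}$ and $X\setminus\{x\}$, for some $x\in X$.
If $X$ is not a module, then its children are the classes of vertices with equal traces on $V(\Gamma)\setminus X$.
In all cases, every vertex outside a node is pure to each of its children.

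We first claim that for every node $X$ and every nonempty $X'\subseteq X$,
\begin{equation}\label{eq:cross}
\text{the edges of $R[X']$ between different children of $X$ have chromatic number at most $\omega(\Gamma[X'])^c$.}
\end{equation}
This is clear if $X$ has at most two children.
Otherwise, let $X_0\supset X_1\supset\dots\supset X_j=X$ be the path in the tree from the nearest ancestor that is a module, and put $L_i=X_{i-1}\setminus X_i$.
Then $|L_1|=1$.
For $1\le i\le j$, only vertices of $L_i$ can fail to be pure to $X_i$, so the children of $X_i$ are the classes of traces on $L_i$.
In particular, $j\ge2$.
Moreover, for $1\le i<j$ and each $y\in L_{i+1}$, some vertex of $L_i$ has opposite adjacency to $y$ and to $X_{i+1}$.
Thus $(L_1\cup\dots\cup L_{j-1},L_j,X')$ is a step, and \eqref{eq:cross} follows.

Divide $R$ into three sets according to the depth, modulo $3$, of the deepest node containing both ends of an edge.
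Fix one of these sets, $R_0$.
It suffices to color $R_0[X]$ for nodes $X$ whose depth has the corresponding residue.
We call the descendants three levels below such a node its \emph{pieces}.
Two pieces in different grandchildren of $X$ are complete or anticomplete to each other.
An edge of $R_0$ between different pieces joins different children of $X$, so it joins two grandchildren that are complete to each other.

Put $t=r\omega^c+1$.
A piece is \emph{wild} if it contains an independent set of $t$ pairwise nonclashing vertices.
In any other piece, a maximal set of pairwise nonclashing vertices has size less than $(t+\omega)^\eta$ by Theorem~\ref{thm:EH}.
Hence $R$ can be colored on that piece with $Q:=(r+1)(t+\omega)^\eta$ colors.
By \eqref{eq:cross}, we can color $R_0$ on the union of all pieces that are not wild with $Q\omega^c$ colors.
We call a set of $Q\omega^c$ colors a \emph{palette}.

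Write $w(Y)=\omega(\Gamma[Y])$ and $d=2c+3$.
We prove by induction on $|X|$ that $R_0[X]$ can be colored with $w^d$ palettes, where $w=w(X)$.
We may assume that $w\ge2$.
For $i\ge1$, let $\mathcal Y_i$ be the set of wild pieces $Y$ with $w/2^{i+1}<w(Y)\le w/2^i$.

In each grandchild containing a member of $\mathcal Y_i$, choose one such member and an independent set witnessing that it is wild.
The union $X'$ of these sets has clique number less than $2^{i+1}$, since a clique in $X'$ gives members of $\mathcal Y_i$ that are pairwise complete.
Color $X'$ by \eqref{eq:cross}, using at most $\min(4^{ci},\omega^c)$ colors.
Each chosen set has $r+1$ vertices of one color, and we give that color to all members of $\mathcal Y_i$ in its grandchild.
A vertex clashes with at most $r$ of any $r+1$ pairwise nonclashing vertices.
Therefore two members of $\mathcal Y_i$ joined by an edge of $R_0$ receive different colors.
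By induction, $R_0$ can be colored on $\bigcup\mathcal Y_i$ with at most $4^{ci}(w/2^i)^d=8^{-i}w^d$ palettes.

Order the $w^d$ palettes.
Reserve the last one for the pieces that are not wild.
Immediately before it, reserve consecutive intervals for $\mathcal Y_1,\mathcal Y_2,\dots$, in this order; these contain at most $w^d/7$ palettes in total.
Each remaining wild piece $Y$ has $w(Y)=w-y>w/2$ for some $y\ge0$, and we color it by induction with the first $(w-y)^d$ palettes.
An edge of $R_0$ from $Y$ to another piece $Y'$ forces $1\le w(Y')\le y$.
So $Y'$ is not wild, or it belongs to a set $\mathcal Y_i$ with $2^{-i}<2y/w$.
These sets $\mathcal Y_i$ use fewer than $\frac47yw^{d-1}$ palettes altogether, so $Y'$ uses only the last $yw^{d-1}$ palettes.
Since $(w-y)^d\le w^d-yw^{d-1}$, the coloring is proper.

We conclude that $\chi(R)\le(Q\omega^{c+d})^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
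Let $G$ be $m$-layered, with $R$ its set of separated edges.
We seek bounds that are polynomial in the clique number of the set under consideration.
If $(U,N,X)$ is a step inside $A$ and $U$ is anticomplete to $X$, then $(U,N)$ is an additional layer for $X$.
In that case $\mathsf P(m+1)$ supplies the bound required by Lemma~\ref{lem:delay}.
In any other step, some vertex of $U$ is complete to $X$.

We apply Lemma~\ref{lem:delay} three times, using the partitions by traces on $N_1,\dots,N_m$.
First, it suffices to bound $\chi(R[A_1])$ when $A_1\subseteq A$ is complete to a vertex $x\in A$.
Second, it suffices to bound $\chi(R')$ for every step $(U,N,A_2)$ in $G[A_1]$, where $R'$ consists of the edges of $R[A_2]$ whose ends have different traces on $N$.
Third, after adding the partition by traces on $N$, it suffices to bound $\chi(R'[A_3])$ when $A_3\subseteq A_2$ is complete to a vertex $p\in A_2$.
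Every vertex of $A_3$ lies in a fixed maximum clique of $G[A_3]$ or has a nonneighbor in it.
So it suffices to bound $\chi(R'[A_4])$ when $A_4\subseteq A_3$ is anticomplete to a vertex $q\in A_3\setminus A_4$.

Eliminate the edge $pq$ and apply \eqref{eq:pivot}.
The graph on $A_4$ is unchanged, as are all adjacencies of the old supports.
The trace of each other vertex on $A_4$ is preserved or complemented, so the partitions of $A_4$ are unchanged.
The set $U\cup\{x\}$ becomes anticomplete to $A_4$, and $x$ remains complete to $U$.
Let $n\in N$.
If $n\cdot p=n\cdot q$, then $n$ remains adjacent to $x$.
Otherwise, $n$ is now adjacent to any vertex of $U$ that had opposite adjacency to $n$ and to $A_2$.
Thus $(U\cup\{x\},N)$ is an additional layer for $A_4$, and all edges of $R'[A_4]$ are separated.
Now $\mathsf P(m+1)$ gives the bound.
\end{proof}

\section{Heavy sets of edges}\label{sec:heavy}

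From here through Section~\ref{sec:coloring}, we assume that $\mathsf P(m)$ fails for an integer $m$ that is sufficiently large in terms of $H$.
For each $j\ge1$, take an $m$-layered graph $G_j$ with $\chi(R_j)>\omega_j^j$, where $R_j$ is its set of separated edges and $\omega_j=\omega(G_j[A_j])$.

To avoid tracking exponents, we fix a nonprincipal ultrafilter on the indices $j$ and suppress the index.
Thus a vertex, a vector, or a set means a sequence of such objects, and a statement holds if it holds for a set of indices in the ultrafilter.
``Finitely many'' refers to a number independent of $j$.
A set $E\subseteq R$ is \emph{light} if $\chi(E)\le\omega^d$ for some $d$ independent of $j$, and \emph{heavy} otherwise.
The set $R$ is heavy, and we have the following.
\begin{enumerate}[label=(H\arabic*)]
\item A union of finitely many light sets is light.
\item If $E$ is heavy and $V(E)$ is covered by at most $\omega^d$ sets, then $E[X]$ is heavy for one of these sets $X$.
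\item If $E$ is heavy, then so is the edge set of one of its components.
\end{enumerate}

For each edge $e\in R$ and each $l$, fix a cover $n_l(e)\in N_l$ adjacent to exactly one end of $e$.
By (H1), we can pass to a heavy set, orient its edges, and keep at least half of the layers, so that $n_l(e)$ is always adjacent to the tail of $e$ and not to its head.
We write $N_l(E)=\{n_l(e):e\in E\}$.

We will make a sequence of selections while shrinking a current heavy set $E$.
To \emph{move past} finitely many vectors is to replace $E$ by a heavy subset such that each of these vectors has a constant trace on $V(E)$ and on each $N_l(E)$.
This is possible by (H1) and (H2).
We also ensure that no vertex selected so far lies in $V(E)$ or in any $N_l(E)$.
This is possible because the edges with a given cover form a bipartite graph.
The members of the new sets $V(E)$ and $N_l(E)$ are called \emph{later}.
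We move past each selection before making the next one.
In particular, a selected vector is orthogonal to the sum of two later covers from the same layer.

A partition of $N_l$ is \emph{fine} if no heavy subset $E'$ of the current set has $N_l(E')$ inside one part.
The partition into singletons is fine.

\begin{lemma}\label{lem:switch}
Let $E$ be heavy, and let a fine partition of each $N_l$ be given.
Then there are adjacent vertices $a,b\in V(E)$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item $\{a,b\}$ is anticomplete to $V(E')$ for some heavy $E'\subseteq E$,
\item each $N_l(E)$ contains three covers in different parts with different traces on $(a,b)$, and
\item $a$ is the head of an edge of $E$ and the tail of an edge of $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $e_0\in E$, move past its covers, and discard all edges with a cover in the same part as one of them.
Call the resulting heavy set $E_1$.
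For $z\in V(E_1)$, let $T_l(z)$ be the set of $n\in N_l(E_1)$ with $z\cdot n\ne z\cdot n_l(e_0)$.
Let $Z$ be the set of vertices that are neither sources nor sinks of $E_1$.
Then $E_1[Z]$ is heavy, and $T_l(z)\ne\emptyset$ for $z\in Z$.

Say that $y,z\in Z$ \emph{clash} if, for some $l$, either $T_l(y)=T_l(z)$ or $T_l(y)\cup T_l(z)$ lies in one part.
For an edge $e=yz$ of $E_1[Z]$, the cover $n_l(e)$ lies in exactly one of $T_l(y)$ and $T_l(z)$.
So only the second kind of clash can occur between its ends.
For fixed $l$, each component formed by such edges has all its covers of layer $l$ in one part, so these edges form a light set by (H3).
Hence the set $E_2$ of edges of $E_1[Z]$ with nonclashing ends is heavy.

Let $K$ be a largest clique of pairwise nonclashing vertices of $Z$, so $2\le|K|\le\omega$.
The vertices that lie in $K$ or clash with a vertex of $K$ are covered by $(2m+1)\omega$ sets inducing no edge of $E_2$.
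For each $x\in K$, the remaining vertices complete to $K\setminus\{x\}$ induce no edge of $E_2$, by the maximality of $K$.
All other vertices have two nonneighbors in $K$.
By (H2), some two vertices $a,b\in K$ satisfy (i), and (iii) holds as $a\in Z$.

On $T_l(a)\cup T_l(b)$, neither the trace on $(a,b)$ nor the part is constant.
So two of its members differ in both respects, and together with $n_l(e_0)$ they give (ii).
\end{proof}

We call $ab$, with its three covers in each layer, a \emph{switch}.
After selecting a switch, we always continue inside the set $E'$ of (i).
Thus successive switches form an induced matching.

\section{Using the layers independently}\label{sec:links}

Two covers in $N_l$ are \emph{linked} if they are linked by $U_l$, and their sum is then a \emph{link} in layer $l$.
A finite set consisting of vertices of $V(E)$ and links between covers of edges of $E$ is \emph{admissible} if its links lie in different layers.

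\begin{proposition}\label{prop:links}
For every $m'$, if $m$ is sufficiently large, then there are a heavy set $E$ and $m'$ layers such that, using only these layers,
\begin{enumerate}[label=\rm(\roman*)]
\item the Gram graph of every admissible set belongs to $\C$, and
\item for each $n\in N_l(E)$, the edges $e\in E$ such that $n_l(e)$ is not linked to $n$ form a light set.
\end{enumerate}
\end{proposition}

The difficulty is that a support may have neighbors among the covers of a preceding layer.
A set $D$ of vertices is \emph{rich} for layer $i$ if the partition of $N_i$ by traces on $D$ is fine.

\begin{lemma}\label{lem:rich}
There is $M$, depending only on $H$, such that for every heavy set and every layer $i$, fewer than $M$ supports $U_l$ with $l>i$ are rich for layer $i$.
\end{lemma}
\begin{proof}
Let $h=|V(H^+)|$ and $M=2^{2h}h^2$, and suppose that $M$ such supports are rich.
All covers in this proof come from layer $i$.
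We maintain a rich set $D_l\subseteq U_l$ in each of these supports, starting with $D_l=U_l$.
If a rich set is divided into two parts, then one of the parts is rich after passing to a heavy subset.

For $j=1,\dots,2h$, do the following.
Select $M+1$ covers with pairwise different traces on every $D_l$.
Select vertices in each $D_l$ witnessing these differences, and move past them.
For each $l$, at most one of the $M+1$ covers agrees with the later covers on all the witnesses in $D_l$.
So one of them, $t_j$, has vertices $u_{j,l}\in D_l$ for all $l$ such that $u_{j,l}\cdot(t_j+n)=1$ for every later cover $n$.
Divide each $D_l$ by the parity of the distance from $u_{j,l}$ in $G[U_l]$, and keep a rich part.
By the pigeonhole principle, we can keep $h^2$ supports and $h$ of the indices $j$ so that the chosen parity is always the same.
Rename these indices $1,\dots,h$, and call $t_1,\dots,t_h$ the \emph{targets}.

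At the end of the proof we will select one last cover $t_\infty$, and we write $\bar n=n+t_\infty$.
The product of $\bar n$ with a vector that we have moved past does not depend on this last choice.
It is zero if $n$ is later than that vector.
Let $G'$ be the Gram graph of the vertices of the $h^2$ supports, the selected vertices of $A$, and the vectors $\bar n$ for the selected covers $n$.
Add to $G$ a new vertex adjacent exactly to the selected covers, including $t_\infty$.
Eliminating the edge between this vertex and $t_\infty$ produces $G'$ as an induced subgraph.
By Lemma~\ref{lem:extra}, we have a contradiction once we obtain every graph on the targets from $G'$ by eliminating a set and deleting vertices.
Observe that $u_{j,l}\cdot\bar t_j=1$ and $u_{j,l}\cdot\bar t_k=0$ for $k>j$.
Hence for each $l$, the traces of $u_{1,l},\dots,u_{h,l}$ on $\bar t_1,\dots,\bar t_h$ form a basis of $\F^h$.

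Suppose first that the parity is odd.
For $j<k$, a shortest path from $u_{j,l}$ to $u_{k,l}$ in $G[U_l]$ has even order.
By Lemma~\ref{lem:path}, $u_{j,l}\wedge u_{k,l}$ is a sum of forms added by eliminating subpaths of this path.
So in each support, the forms added by induced paths of even order span all alternating forms on the targets.
Greedily choose one such path in each of $\binom h2$ supports so that their forms are a basis.
The supports are pairwise anticomplete, so eliminating a suitable subfamily of these paths gives any desired graph on the targets.

Suppose now that the parity is even.
We perform $\binom h2$ rounds.
Each round selects a switch $ab$, two of its covers $n,n'$, and induced paths of odd order in two unused supports.
We call $\bar n,\bar n'$ \emph{connectors}.
We maintain the following.
\begin{itemize}
\item The traces of the connectors form a basis of the dual of the radical of the union of the paths.
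\item Let $\hat t_j$ be the vector orthogonal to this radical that is obtained from $\bar t_j$ by adding connectors.
Then the forms $a\wedge b$ on $\hat t_1,\dots,\hat t_h$, one for each switch, are linearly independent.
\end{itemize}
After each round we move past the vectors spanning the radicals of its paths.
New connectors are therefore orthogonal to the earlier radicals and switches, as well as to all $u_{j,l}$.
In particular, a new round does not change the earlier forms.

Consider a new round, with supports $U_l$ and $U_{l'}$.
Select three switches in succession by Lemma~\ref{lem:switch}, using the partition by traces on $D_{l'}$.
We can arrange that covers of different switches have different traces on $D_l$ and on $D_{l'}$.
Select witnesses for all differences among these traces, and move past them.
For each of $D_l$ and $D_{l'}$, the later covers agree on the witnesses with covers of at most one switch.
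Let $ab$ be a switch with no such agreement.
Let $n,n'$ be two of its covers whose traces on $(a,b)$ differ from that of the later covers.
Then $\bar n,\bar n'$ have independent traces on $(a,b)$ and on $D_{l'}$, and $\bar n$ has a nonzero trace on $D_l$.
Add a combination of $\bar n,\bar n'$ to each $\hat t_j$ to obtain a vector $\tilde t_j$ orthogonal to $a$ and $b$.

We use the following observation for both supports.
Let $x$ be a nonempty sum of vectors $\tilde t_j$, and let $d\in\langle\bar n,\bar n'\rangle$ satisfy $v\cdot d=1$ for some $v\in D_l$.
Then some induced path of odd order in $U_l$ has a radical vector $\rho$ with $\rho\cdot x=\rho\cdot d=1$.
Indeed, some $u=u_{j,l}$ has $u\cdot x=1$ and $u\cdot d=0$.
A shortest path $p_1\cdots p_r$ from $u$ to $v$ has odd order $r\ge3$.
Take $\rho=\varepsilon p_1+(p_3+p_5+\dots+p_{r-2})+\varepsilon'p_r$, choosing first $\varepsilon'$ and then $\varepsilon$.

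The earlier forms do not span all alternating forms.
So there is a nonzero alternating $h\times h$ matrix $\xi$ such that $\varphi\wedge\psi$ lies outside their span whenever $\varphi^{\mathsf T}\xi\psi=1$.
By the observation, choose $\rho$ in $U_l$ such that $\rho\cdot\bar n=1$ and $\varphi=(\rho\cdot\tilde t_j)_j$ satisfies $\varphi^{\mathsf T}\xi\ne0$.
Let $d$ be the nonzero vector of $\langle\bar n,\bar n'\rangle$ orthogonal to $\rho$.
Choose $\rho'$ in $U_{l'}$ such that $\rho'\cdot d=1$ and $\psi=(\rho'\cdot\tilde t_j)_j$ satisfies $\varphi^{\mathsf T}\xi\psi=1$.
The new vector $\hat t_j$ is $\tilde t_j+\varphi_jd_1+\psi_jd_2$, where $d_1,d_2$ is the basis of $\langle\bar n,\bar n'\rangle$ dual to $\rho,\rho'$.
So the new form $a\wedge b$ equals $\varphi\wedge\psi$, and both conditions are maintained.

Finally, apply Lemma~\ref{lem:elim} with $K$ the union of the paths and $B$ the set of connectors.
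The paths are anticomplete to $A$.
Hence the switches remain an induced matching, and their traces on the targets are their traces on the vectors $\hat t_j$.
Eliminating a suitable set of switches gives any desired graph on the targets.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
By passing to heavy subsets, we may assume that for all $i<l$, either $U_l$ is rich for layer $i$, or every vertex of $U_l$ is pure to $N_i(E)$.
By Lemma~\ref{lem:rich}, we can keep $m'$ layers such that the second alternative always holds.

Suppose that (ii) fails for a cover $n$ in layer $l$.
Pass to a heavy set whose covers in layer $l$ are different from $n$ and not linked to it.
By Lemma~\ref{lem:three}, any two of these covers are linked, so (ii) now holds for this layer.
We do this for every layer.

For (i), let an admissible set contain the links $n_l+n_l'$ for $l\in I$, witnessed by $K_l\subseteq U_l$ and $\rho_l$.
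Put $K=\bigcup_{l\in I}K_l$ and $B=\{n_l':l\in I\}$.
The matrix $(\rho_l\cdot n'_k)$ is triangular with ones on its diagonal.
Since $n_l+n_l'$ is orthogonal to $\rho_l$, we can add to it a vector of $\langle K_l\rangle$ to make it orthogonal to $K_l$.
Each support is orthogonal to $A$, to the other supports, and to the links in the other layers.
So the corrected links are orthogonal to $K$, and the Gram graph is unchanged.
Now apply Lemma~\ref{lem:elim}.
\end{proof}

We keep these layers and this heavy set.
By (ii), when we move past a cover, we can and will ensure that it is linked to all later covers in its layer.

\section{Defects}\label{sec:defects}

A \emph{reference} is a selection of a vertex $g$ and an edge $e$ such that, after moving past $g$ and the covers of $e$, the vertex $g$ is anticomplete to the later vertices of $A$, and
\[
g\cdot n_l(e)\ne g\cdot n\quad\text{for every layer $l$ and every later cover $n\in N_l$.}
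\]

\begin{lemma}\label{lem:reference}
After passing to a heavy subset $E$ and to a subset of the layers, whose size tends to infinity with $m$, there are constants $\alpha,\nu,\gamma_0,\gamma_{kl}\in\F$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Every heavy subset of $E$ contains a reference $(g,e)$ such that $n_k(e)\cdot z=\alpha$, $g\cdot n=\nu$, and $n_k(e)\cdot n=\gamma_{kl}$ for all $k\ne l$, all later $z\in A$, and all later $n\in N_l$.
\item The value of $\gamma_{kl}$ depends only on whether $k<l$.
\item $n_k(e)\cdot n_l(e)=\gamma_0$ for all $e\in E$ and all $k\ne l$.
\end{enumerate}
\end{lemma}
\begin{proof}
In any heavy set, let $g$ be the vertex $a$ of Lemma~\ref{lem:switch}, and move past $g$ and the covers of an edge entering $g$ and of an edge leaving $g$.
In each layer, one of these two edges satisfies the displayed condition, so one of them does in at least half of the layers.
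There are finitely many possibilities for this set of layers and for the constants in (i), if we allow them to depend on the layers.
Whenever one possibility is absent from some heavy subset, we pass to that subset.
Eventually one possibility occurs in every heavy subset.
By (H1), we can also make each $n_k(e)\cdot n_l(e)$ independent of $e$.
Ramsey's theorem, applied to the layers, completes the proof.
\end{proof}

From now on, all references are as in (i).
For $z\in V(E)$ and a cover $n$, define
\[
\tau(z,n)=z\cdot n+\alpha.
\]
Let $s$ be a sufficiently large absolute constant; its value is determined in Section~\ref{sec:coloring}.

Let $Y$ be an admissible set with $|Y|\le s$, and let $x_1,x_2,x_3$ be covers from three different layers that $Y$ does not use.
We call these covers \emph{tests}.
Extend the Gram graph of $Y$ by making $x_i$ adjacent to a vertex $z\in Y$ if $\tau(z,x_i)=1$, and to a link $d\in Y$ if $d\cdot x_i=1$.
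We say that $(Y;x_1,x_2,x_3)$ is a \emph{defect} if $Y=W\cup\{y,y'\}$, where $W$ is nonsingular and, after eliminating $W$,
\begin{quote}
$y$ and $y'$ are nonadjacent, and the tests have the traces $(1,0)$, $(0,1)$, and $(1,1)$ on $(y,y')$.
\end{quote}
In this case $\rad Y$ has dimension two, and the tests give its three nonzero linear functionals.
To see the motivation, think of $y,y'$ as chords of a circle and of covers as points on it.
Two chords that do not cross divide the points into at most three classes.

\begin{proposition}\label{prop:defect}
If $m$ is sufficiently large, then there are a heavy set and $s$ layers that contain no defect.
\end{proposition}
\begin{proof}
Suppose that every heavy subset of $E$ has a defect in any $s$ prescribed layers.
We construct $H$ as a pivot-minor of the Gram graph of an admissible set, contradicting Proposition~\ref{prop:links}.
Let $h=|V(H)|$ and $D=h(h-1)$.
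The number of layers that we use is bounded in terms of $h$.

To select a \emph{block}, select references $(g_1,e_1),\dots,(g_4,e_4)$ and then a defect $(Y;x_1,x_2,x_3)$ in $s$ unused layers.
Put $K=Y\cup\{g_1,g_2,g_3\}$.
For $i\le3$, let $t_i$ be the link between $x_i$ and the cover of $e_i$ in the same layer.
Then $t_i$ has the trace on $Y$ that the definition of a defect prescribes for $x_i$.
We have $\rad K=\rad Y\oplus\langle g_1,g_2,g_3\rangle$.
The trace $u_i$ of $t_i$ on $(g_1,g_2,g_3)$ is $0$ before position $i$, is $1$ in position $i$, and is $\alpha+\nu$ afterwards.
So $u_1,u_2,u_3$ are independent.

Let $\Omega$ be the quotient of the dual of $\rad K$ by the span of the traces of $t_1,t_2,t_3$.
It has dimension two.
The only nonzero member of that span that vanishes on $\rad Y$ comes from $t_1+t_2+t_3$, and its trace on $(g_1,g_2,g_3)$ is $u_1+u_2+u_3$.
In every layer $l$, the vector $n_l(e_i)+n_l(e_4)$ has trace zero on $Y$ and trace $u_i$ on $(g_1,g_2,g_3)$.
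It follows that
\begin{equation}\label{eq:four}
\text{in every layer, the covers of $e_1,e_2,e_3,e_4$ represent the four elements of $\Omega$.}
\end{equation}

We also want $K$ to be anticomplete to the later vertices of $A$.
To achieve this, select two blocks in succession.
If the second has this property, keep it and discard the first.
Otherwise, some member $p$ of the set $Y$ of the second block is adjacent to all later vertices of $A$.
Select one more reference, with vertex $q$, and keep the first block together with the edge $pq$, which we will eliminate.
Let $x$ be a vector selected before the second block, and let $z\in A$ be later than $q$.
Then $x\cdot q=x\cdot z$, and $x\cdot p$ equals $x\cdot z$ if $p$ is a vertex and $0$ if $p$ is a link.
By \eqref{eq:pivot}, eliminating $pq$ makes $x\cdot z=0$ and preserves the product of any two such vectors $x$.
It also preserves the product of two later vertices of $A$, and every product with a sum of two later covers from one layer.

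In this way, select $hD$ blocks, and after them select $\binom h2$ switches.
Eliminate the edges $pq$ in the order of their selection.
Elimination acts linearly on the remaining vectors, so we can choose further links afterwards.
Now the sets $K$ of the blocks and the switches are pairwise anticomplete, and \eqref{eq:four} still holds.
Moreover, for each block or switch, all covers in a given layer that belong to subsequent blocks and switches have the same trace on it.
Consequently, a link between covers of two different blocks or switches has trace zero on every block that precedes both.
Let $Z$ be the set of the $D$ vertices of the switches.
In each layer, the traces on $Z$ of the covers of the switches span $\F^Z$ affinely, since the differences within a switch span its two coordinates and vanish on the preceding switches.

Divide the blocks into $h$ groups of $D$ consecutive blocks.
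Consider a group, and number its blocks $1,\dots,D$.
We choose links $\lambda_0,\dots,\lambda_D$ and $\mu_1,\dots,\mu_D$, each in its own unused layer.
For $0<i<D$, the link $\lambda_i$ joins a cover in \eqref{eq:four} for block $i$ to one for block $i+1$.
The links $\lambda_0$, $\lambda_D$, and $\mu_i$ join such a cover for block $1$, $D$, and $i$, respectively, to a cover of a switch.
Put $y_0=\lambda_0$.
For $i=1,\dots,D$, use \eqref{eq:four} to choose the ends of $\lambda_{i-1},\mu_i,\lambda_i$ in block $i$ so that $y_{i-1},\mu_i,\lambda_i$ represent the three nonzero elements of its space $\Omega$.
Then exactly one nonempty sum of $y_{i-1},\mu_i,\lambda_i$ and the links $t_1,t_2,t_3$ of block $i$ vanishes on its radical.
Call this sum $y_i$; it involves $y_{i-1}$, $\mu_i$, and $\lambda_i$.
By induction, $y_D$ is the only nonempty sum of the $5D+1$ links of the group that vanishes on the radicals of all its blocks.

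Apply Lemma~\ref{lem:elim} to the union of the sets $K$.
Let $X$ consist of $Z$ and the $h$ links $\lambda_D$, and let $B$ consist of all other links $\lambda_i,\mu_i,t_i$.
The hypothesis holds because the links of a group vanish on the preceding groups.
The graph on $Z$ remains a matching.
The vertex $\lambda_D$ of a group acquires the trace on $Z$ of $y_D+y'$, where $y'$ is a sum of links from subsequent groups.
Which links occur in these sums does not depend on the switch covers chosen as the ends of the $\mu_i$.
A sum of $D$ subsets of $\F^Z$, each spanning it affinely, is all of $\F^Z$.
So, choosing these ends from the last group to the first, we can give the $h$ vertices $\lambda_D$ arbitrary traces on $Z$.

Assign one switch $ab$ to each pair of these $h$ vertices.
Make one vertex of the pair adjacent to $a$ and the other adjacent to $b$, with no other edges to $Z$.
Eliminating $ab$ changes the adjacency of that pair only.
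So we obtain $H$, a contradiction.
\end{proof}

\section{Coloring without defects}\label{sec:coloring}

We keep $s$ layers, renamed $1,\dots,s$, and the constants of Lemma~\ref{lem:reference}.
This section proves the following.

\begin{proposition}\label{prop:color}
If $s$ is sufficiently large, then every heavy subset of $E$ contains a defect.
\end{proposition}

Suppose that some heavy subset has no defect; we work inside it.
For covers $n\in N_k$ and $x\in N_l$ with $k\ne l$, define
\[
\beta(n,x)=n\cdot x+\gamma_{kl}.
\]
If $n$ is a cover of a reference, then $\tau(z,n)=0$ and $\beta(n,x)=0$ for all later $z$ and $x$.
Throughout this section, covers that occur together in a configuration come from different layers, except for the two ends of a link.
There are three cases, according to the values of $\gamma_{12}$, $\gamma_{21}$, and $\gamma_0$.

In the first two cases, we begin by selecting three references with edges $e_1,e_2,e_3$, and we let $E_1$ be the heavy set that remains.
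For $n\in N_l(E_1)$, put $n^{(i)}=n+n_l(e_i)$.
For $z\in V(E_1)$ and covers $n,x$ of edges of $E_1$, we have
\begin{equation}\label{eq:promote}
n^{(i)}\cdot z=\tau(z,n),\qquad n^{(i)}\cdot x=\beta(n,x),\qquad n^{(i)}\cdot x^{(j)}=\beta(n,x)\quad\text{if } i>j.
\end{equation}
Let $Z$ be the set of vertices that are neither sources nor sinks of $E_1$, so that $E_1[Z]$ is heavy.
For $z\in Z$, let $T(z)$ be the set of covers $n$ of edges of $E_1$ with $\tau(z,n)=1$.
Each $T(z)$ contains all the covers of some edge.
The ends of each edge of $E_1[Z]$ can be named $y,z$ so that all its covers lie in $T(y)\setminus T(z)$.
Eliminating an edge $yz$ of $G[Z]$ adds $\tau(y,\cdot)\wedge\tau(z,\cdot)$ to $\beta$.

\subsection{The circle case}

\begin{lemma}\label{lem:circlecase}
We have $\gamma_{12}=\gamma_{21}$.
\end{lemma}
\begin{proof}
Suppose not.
Then $\beta(n,x)+\beta(x,n)=1$, and we write $x\prec n$ if $\beta(n,x)=1$.
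This orients every pair of covers from different layers.
A cover $o$ of $e_3$, used as a test, is adjacent to $n^{(1)}$ and $n^{(2)}$ for every $n$, and to no vertex of $Z$.
The following two statements hold for $\prec$ and $T$, and they also hold after eliminating any one edge of $G[Z]$.
\begin{enumerate}[label=(C\arabic*)]
\item There is no cycle $x\prec n\prec x'\prec n'\prec x$.
\item If $x\prec n\prec x'$ and $x,x'\in T(z)$, then $n\in T(z)$.
\end{enumerate}
Indeed, if (C1) fails, then by \eqref{eq:promote} one of the pairs $\{n^{(1)},n'^{(2)}\}$ and $\{n^{(2)},n'^{(1)}\}$ is nonadjacent, and it forms a defect with the tests $x,x',o$.
If (C2) fails, then $\{z,n^{(1)}\}$ forms a defect with the same tests.
An eliminated edge plays the role of $W$.

Let $n\notin T(z)$.
By (C2), the members of $T(z)$ outside the layer of $n$ either all precede $n$ or all follow $n$.
We write $z\prec n$ or $n\prec z$ accordingly.
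If $z\prec x\prec n$, then $n\notin T(z)$ by (C2).
Also $n\prec z$ is impossible, since covers $u\prec u'$ in $T(z)$ would give the cycle $n\prec u\prec u'\prec x\prec n$.
Hence
\begin{equation}\label{eq:mono}
z\prec x\prec n\ \text{ implies }\ z\prec n,\qquad\text{and similarly}\qquad n\prec x\prec z\ \text{ implies }\ n\prec z.
\end{equation}
We next relate adjacency in $G[Z]$ to this order.
\begin{enumerate}[label=(C\arabic*),start=3]
\item If $y\prec n\prec z$, then $y$ and $z$ are nonadjacent.
\item If $x\prec z\prec x'$ and $x,x'\in T(y)$, then $y$ and $z$ are nonadjacent.
\item If $T(y)\setminus T(z)$, $T(y)\cap T(z)$, and $T(z)\setminus T(y)$ contain covers from three different layers, one each, then $y$ and $z$ are adjacent.
\end{enumerate}
For (C3), take $u\prec u'$ in $T(y)$ and $v\in T(z)$.
By \eqref{eq:mono}, we have $u,u'\notin T(z)$, $v\notin T(y)$, and $u\prec v$.
Eliminating an edge $yz$ would create the cycle $v\prec u\prec u'\prec n\prec v$.
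For (C4), take $u\prec u'$ in $T(z)$.
They lie in $T(y)$ by (C2), and $x\prec x'$ by (C1).
Eliminating an edge $yz$ would create the cycle $x'\prec u\prec u'\prec x\prec x'$.
Statement (C5) holds because there is no defect.

Our last local statement is the following.
\begin{enumerate}[label=(C\arabic*),start=6]
\item If $X\subseteq Z$ and some cover $u$ lies in $T(z)$ for all $z\in X$, then $\chi(E_1[X])\le\omega^2$.
\end{enumerate}
For $y,z\in X$, write $y\sqsubset z$ if $yz$ is an edge of $G$ and every layer has a cover $n\in T(y)$ with $n\prec z$.
We claim that $\sqsubset$ is transitive.
Let $y\sqsubset z\sqsubset w$, and take $n\in T(y)$ and $n'\in T(z)$ with $n\prec z$ and $n'\prec w$.
Then $n\prec n'\prec u$ and $n\prec u$.
So $n'\in T(y)$ by (C2), and $n\prec w$ by \eqref{eq:mono}.
The layer of $n$ is arbitrary as far as the conclusion $n\prec w$ is concerned.
If $y$ and $w$ were nonadjacent, then eliminating $zw$ would give $n\prec u\prec n'$ with $n,n'\in T(y)$ and $u\notin T(y)$, contrary to (C2).
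Thus $\sqsubset$ is a partial order whose chains are cliques.
The same is true of the relation defined with $z\prec n$ in place of $n\prec z$.
By (C4), the ends of each edge of $E_1[X]$ are comparable in one of these two orders.
This proves (C6).

We now represent the vertices by intervals.
For a cover $n$, define a vector indexed by $Z$ whose entry at $z$ is $-1$, $0$, or $1$ according as $n\prec z$, $n\in T(z)$, or $z\prec n$.
Preorder the covers by comparing these vectors coordinatewise.
By \eqref{eq:mono}, covers from different layers are comparable.
Let $P$ be a maximal chain, with ties ordered arbitrarily.
Then $I_z=P\cap T(z)$ is an interval of $P$.

Each $I_z$ meets at least $s-2$ layers.
To see this, choose a member of $T(z)$ from each layer and list them in order.
Each one other than the first and the last either belongs to $P$ or is incomparable with a member of $P$.
Such a member of $P$ is in the same layer and lies between the first and the last, so it belongs to $T(z)$.

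Cut $P$ greedily into consecutive segments, each meeting exactly three layers, except that the last may meet fewer.
Let $\ell(z)$ and $r(z)$ be the indices of the first and the last segment that $I_z$ meets.
Then $r(z)\ge\ell(z)+2$, and $I_z$ contains all segments in between.
By (H2), it suffices to color a set $Z'\subseteq Z$ on which the parities of $\ell$ and of $r$ are constant.
By (C6), the edges of $E_1[Z']$ whose ends have the same value of $\ell$ can be colored with $\omega^2$ colors, and likewise for $r$.
By (C3) and (C4), the ends $y,z$ of every other edge can be named so that
\[
\ell(y)<\ell(z)\le r(y)+1\quad\text{and}\quad r(y)<r(z).
\]
This condition says that the real intervals $[\ell(y),r(y)+\frac32]$ and $[\ell(z),r(z)+\frac32]$ intersect and neither contains the other.
So it defines a circle graph $J$ on $Z'$.

List the vertices of a clique of $J$ by increasing $\ell$, and discard the first two.
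Any two remaining vertices $y,z$, in this order, satisfy $\ell(y)+2\le\ell(z)\le r(y)-2\le r(z)-4$.
By (C5), they are adjacent in $G$.
Hence $\omega(J)\le\omega+2$, and Theorem~\ref{thm:circle} gives $\chi(E_1[Z'])\le7\omega^4(\omega+2)^2$.
So $E_1[Z]$ is light, a contradiction.
\end{proof}

From now on, $\gamma_{kl}=\gamma$ is constant and $\beta$ is symmetric.

\subsection{The line graph case}

\begin{lemma}\label{lem:linecase}
We have $\gamma_0=\gamma$.
\end{lemma}
\begin{proof}
Suppose not, so that $\beta(n,n')=1$ for any two covers of the same edge.
We claim the following.
\begin{enumerate}[label=(L)]
\item If $\beta(x,u)=\beta(u,x')=1$, then $\beta(x,x')=1$.
The same holds after eliminating a nonsingular set $W$ that consists of at most three vertices of $Z$ and at most one link $n^{(3)}$.
\end{enumerate}
For $i,j\in\{1,2,3\}$, a cover of $e_i$ used as a test is adjacent to a link $n^{(j)}$ exactly when $i=j$, and it is adjacent to no vertex of $Z$.
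So if (L) failed, then $W\cup\{x^{(1)},x'^{(2)}\}$ would form a defect with the test $u$, a cover of $e_1$, and a cover of $e_2$.

By (L), the covers of edges of $E_1$ fall into \emph{classes}, with the covers of each edge in one class, such that $\beta(n,x)=1$ exactly when $n$ and $x$ are in the same class.
The edges whose covers lie in a given class form a light set, because a heavy set contains a reference and a later edge, and these are in different classes.
Let $S(z)$ be the set of classes that meet $T(z)$.

Suppose that $T(z)$ contains all covers of an edge, among them $d$ and $d'$, and that they lie in the class $C$.
Eliminate the edge between $z$ and $d^{(3)}$.
Afterwards, $\beta(d',u)=\tau(z,u)$ for $u\notin C$, and $\beta$ is unchanged on pairs outside $C$.
By (L), $T(z)$ meets at most one class other than $C$, and it contains that class entirely.
If there is such a class, then exchanging the roles of the two classes shows that $T(z)$ also contains $C$.
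Thus each $z\in Z$ is either \emph{single}, with $|S(z)|=1$, or \emph{double}, with $T(z)$ the union of two classes.

We first color the double vertices.
Adjacent double vertices $y,z$ have $S(y)\cap S(z)\ne\emptyset$.
Otherwise, after eliminating $yz$, covers from the two classes of $y$ and from one class of $z$ would violate (L).
By the absence of defects, double vertices with $|S(y)\cap S(z)|=1$ are adjacent.
So the distinct sets $S(z)$ are the edges of a simple graph of maximum degree at most $\omega$, whose vertices are the classes.
Take a proper edge coloring of this graph with $2\omega$ colors.
The ends of an edge of $E_1[Z]$ have different sets $T$, so this colors $E_1$ properly on the double vertices.

We next color the single vertices.
The edges of $E_1$ whose ends have the same class form a light set by (H3), since each of their components has all its covers in one class.
Let $y,z,w$ be single vertices with three different classes, such that $z$ is adjacent to $y$ and $w$.
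Suppose that $y$ and $w$ are nonadjacent.
Take $u_y\in T(y)$, $u_z\in T(z)$, and $u_w,d\in T(w)$.
Eliminate $yz$, and then the edge between $w$ and $d^{(3)}$.
This gives $\beta(u_z,u_y)=\beta(u_y,u_w)=1$ and $\beta(u_z,u_w)=0$, contrary to (L).
So $y$ and $w$ are adjacent.
Hence any ordering of the classes gives a transitive orientation of the edges of $G$ between single vertices of different classes, and these edges can be colored with $\omega$ colors.

By (H1) and (H2), $E_1[Z]$ is light, a contradiction.
\end{proof}

\subsection{The remaining case}

\begin{proof}[Proof of Proposition~\ref{prop:color}]
By Lemmas~\ref{lem:circlecase} and~\ref{lem:linecase}, $\beta$ is symmetric and vanishes on any two covers of the same edge.

Select a long sequence of \emph{stages}, each consisting of a reference followed by a switch $ab$.
In each layer, a stage has covers in six \emph{roles}: the cover $r$ of the reference, the three covers of the switch, and the covers of an edge entering $a$ and of an edge leaving $a$.
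We call the last two roles \emph{special}.
By Ramsey's theorem, we can keep eight layers such that all products among the selected and later vertices and covers depend on the layers only through their order.
By the pigeonhole principle, we can then keep twenty stages that have the same internal products and the same products with later vertices and covers.
These requirements determine $s$.
We write $y_j$ for the cover in role $y$ of the $j$-th stage, and we suppress its layer.
Covers from different stages in the same layer are linked.

First, $\beta$ vanishes on covers from different stages.
Otherwise, by symmetry, some role $y$ has $\beta=1$ with all later covers in higher layers.
Take the link $d=y_2+y_6$ in the lowest layer, and the link $d'=y_4+r_i$ with $i\in\{1,3\}$ in the next layer.
Since $d\cdot r_1=0$ and $d\cdot r_3=1$, we can choose $i$ so that $d\cdot d'=0$.
Then $\{d,d'\}$ and the tests $r_3,r_5,r_7$ form a defect.

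Second, $\beta(p_j,x_j)=0$ for every special role $p$ and every role $x$.
Otherwise, the links $p_1+p_2$ and $p_2+p_3$ form a defect with the tests $x_1,x_2,x_3$, taken in layers in the appropriate order.
Here the two links are nonadjacent because the two copies of $p_2$ are covers of the same edge.

Now choose seven stages in order, and use them alternately for a reference and for a switch.
Call the covers of these references $r_1,\dots,r_4$ and the switches $a_1b_1,a_2b_2,a_3b_3$.
We want every cover that precedes a switch to have $\tau=0$ on both of its vertices.
If this fails, then some role $y$ has $\tau=1$ on all later vertices.
In that case, leave three spare stages between $r_j$ and the switch $a_jb_j$.
Form a link $c_j=y+r$ from the first two, and let $q_j$ be the vertex of the reference of the third.
The link $c_j$ is adjacent to all later vertices of $A$, and it is orthogonal to the other links $c_k$, to all covers from other stages, and to all preceding vertices of $A$.
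By Lemma~\ref{lem:elim}, eliminating the three edges $c_jq_j$ replaces $a_j,b_j$ by $a_j+q_j,b_j+q_j$.
It preserves $\beta$ on the covers from the other stages, and the switches remain an induced matching.
So the desired property holds for all covers from the seven chosen stages.

Call $(\tau(a_j,x),\tau(b_j,x))$ the \emph{pattern} of a cover $x$ on the $j$-th switch.
This pattern is zero if $x$ precedes the switch, and it has a fixed value $\sigma$ if $x$ follows it.
The covers of the switch itself have at least three patterns.
We define links $d,d'$ and a nonzero $\pi\in\F^2$ as follows.
If $\sigma\ne0$, let $d=r_1+r_3$, $d'=r_2+r_4$, and $\pi=\sigma$.
If $\sigma=0$, let $p$ be a special role whose pattern $\pi$ on its own switch is nonzero, and let $d=p_1+p_2$ and $d'=p_2+p_3$, where the indices now refer to the switches.
In both cases, the patterns of $d$ on the three switches are $\pi,\pi,0$, and those of $d'$ are $0,\pi,\pi$.
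Let $x_j$ be a cover of the $j$-th switch whose pattern on it is neither $0$ nor $\pi$.

By the first two steps, $d$ and $d'$ are orthogonal to each other and to $x_1,x_2,x_3$.
Eliminate the three switches.
By \eqref{eq:pivot}, $d$ and $d'$ remain nonadjacent, and the traces of $x_1,x_2,x_3$ on $(d,d')$ become $(1,0)$, $(1,1)$, and $(0,1)$.
This is a defect, a contradiction.
\end{proof}

\section{Completing the proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s$ as in Proposition~\ref{prop:color}.
Choose $m$ so large that, after Proposition~\ref{prop:links} and Lemma~\ref{lem:reference}, enough layers remain for Proposition~\ref{prop:defect}.
Suppose that $\mathsf P(m)$ fails.
By Proposition~\ref{prop:defect}, there are a heavy set and $s$ layers with no defect, and this contradicts Proposition~\ref{prop:color}.
Hence $\mathsf P(m)$ holds.

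Applying Proposition~\ref{prop:reduce} $m$ times, we obtain $\mathsf P(0)$.
Every nonempty graph $G\in\C$ is $0$-layered with $A=V(G)$, and all its edges are separated.
Therefore $\chi(G)\le\omega(G)^c$ for an integer $c$ depending only on $H$.
\end{proof}

\end{document}
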